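\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath, amssymb, amsfonts, amsthm, enumerate}

\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{claim}[theorem]{\bf Claim}
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{prop}[theorem]{\bf Proposition}
\newtheorem{conj}[theorem]{\bf Conjecture}
\newtheorem{question}[theorem]{\bf Question}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ee}{\mathrm{e}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Transversals in Latin squares with an orthogonal mate]{On the number of transversals in Latin squares with an orthogonal mate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An order-$n$ Latin square with an orthogonal mate has $n$ disjoint transversals. We prove that it has $n^{(1-o(1))n}$ transversals in all, which is optimal up to the $o(1)$ term. More generally, we prove a removal lemma: if a Latin square has at most $n^{(1-\eps)n}$ transversals, then some set of $o(n^2)$ cells meets all of them. We also show that a Latin square with at least one and at most $n^{(1-\eps)n}$ transversals has an approximately abelian structure.
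\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

A {\em Latin square} of order $n$ is an $n\times n$ array on $n$ symbols in which no symbol is repeated in a row or a column. A {\em transversal} is a set of $n$ cells, no two of which share a row, a column or a symbol. A Latin square has an {\em orthogonal mate} exactly when its cells can be partitioned into transversals, and this is how transversals entered combinatorics. See~\cite{Wa11} for a survey.

Write $T(L)$ for the number of transversals of $L$. Its maximum is known on the exponential scale. Taranenko~\cite{Ta15} proved that $T(L)\le((1+o(1))n/\ee^2)^n$, and Glebov and Luria~\cite{GL16} gave an entropy proof of this bound together with a matching construction. The bound is also attained by random Latin squares~\cite{Kw20}, by squares satisfying a spectral quasirandomness condition~\cite{EMM23}, and by the tables of abelian groups of odd order~\cite{EMM19}.

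Much less is known about lower bounds. The cyclic square of even order has no transversal. Ryser's conjecture, that $T(L)>0$ whenever $n$ is odd, is open, although Montgomery~\cite{Mo23} proved that every large Latin square has a partial transversal of size $n-1$. Glebov and Luria asked whether every square of odd order attains Taranenko's bound. Dai, Divoux and Kelly~\cite{DDK25} showed that the answer is no, and Luria~\cite{Lu26} found squares of odd order with at most $((2/3+o(1))n/\ee^2)^n$ transversals. The following conjecture takes the place of that question.

\begin{conj}[Dai, Divoux and Kelly~\cite{DDK25}]
\label{conj:ddk}
There is a constant $C$ such that every Latin square of large odd order $n$ has at least $(n/C)^n$ transversals.
\end{conj}

This conjecture asserts both that transversals exist and that they are abundant. We study the second assertion. To our knowledge, no superexponential lower bound was known even for general Latin squares with an orthogonal mate. Our main result gives the correct exponent under a much weaker hypothesis, for orders of either parity.

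\begin{theorem}
\label{thm:main}
For all $\alpha,\eps>0$ and all sufficiently large $n$, every order-$n$ Latin square $L$ with $\alpha n$ pairwise disjoint transversals satisfies
\[
T(L)\ge n^{(1-\eps)n}.
\]
In particular, $\log T(L)=(1+o(1))n\log n$ for every Latin square with an orthogonal mate.
\end{theorem}

The union of a maximal family of disjoint transversals meets every transversal. So Theorem~\ref{thm:main} is a removal lemma: if $T(L)<n^{(1-\eps)n}$, then deleting $o(n^2)$ cells destroys all transversals of $L$.

A single transversal does not suffice. For every even $n\ge10$, Ghafari and Wanless~\cite{GW24} constructed a square that has transversals, all of which share $\lfloor n/6\rfloor$ cells. They also asked whether a square of odd order can have exactly one transversal. Our second result shows that all examples of this kind are nearly abelian.

\begin{theorem}
\label{thm:structure}
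For every $\eps>0$ there is a $C$ such that the following holds for large $n$. If $0<T(L)\le n^{(1-\eps)n}$, then there are an abelian group $G$, a set $S\subseteq G$ with $|S|\le C$, and a labelling $\lambda$ of the rows, columns and symbols by elements of $G$, such that
\begin{itemize}
\item $\lambda(r)+\lambda(c)+\lambda(s)\in S$ for all but $\eps n^2$ cells $(r,c,s)$ of $L$;
\item outside a set of $\eps n$ rows, columns and symbols, no label is used more than $C$ times.
\end{itemize}
\end{theorem}

These results fall short of Conjecture~\ref{conj:ddk} in two ways. We assume that transversals exist, so we do not prove Ryser's conjecture. We also obtain $n^{(1-o(1))n}$ rather than $(n/C)^n$.

The proof uses the entropy bound of~\cite{Ra97,GL16,Lu17} in reverse. If a set of rows, columns and symbols nearly attains that bound, then almost any cell can be removed from it at a bounded cost. This can be repeated a linear number of times, which turns the set into an absorber. The link between nearly maximal counts and flat marginals comes from Johansson, Kahn and Vu~\cite{JKV08} and Cuckler and Kahn~\cite{CK09}. The random greedy count is standard, see~\cite{Ke18,Kw20}. Lattice conditions for perfect matchings were developed by Keevash and Mycroft~\cite{KM15}. Combining absorption with the approximate algebraic structure of an arbitrary Latin square is an idea of Montgomery~\cite{Mo23}, and absorbers in the setting of the Hall--Paige conjecture appear in~\cite{MP22,DHP26}. We also use an ultralimit in the manner of~\cite{BGT12} and a stability argument that goes back to Hyers~\cite{Hy41}. Apart from textbook facts, the proofs are self-contained.

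Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:rich} contains the entropy argument, and Section~\ref{sec:absorb} the absorption lemma. We prove Theorem~\ref{thm:structure} in Section~\ref{sec:structure} and Theorem~\ref{thm:main} in Section~\ref{sec:main}. Section~\ref{sec:concl} lists some open questions.

\section{Preliminaries}
\label{sec:prelim}

We argue with a sequence of Latin squares $L$ of orders $n\to\infty$, and take all limits along a fixed non-principal ultrafilter. Thus every bounded sequence converges. If a statement holds for each fixed value of a parameter, then it also holds when the parameter tends to its limit slowly enough. The letters $c$ and $C$ denote positive constants independent of $n$, which may change from line to line.

We view $L$ as a $3$-partite hypergraph. Its {\em vertices} are the rows, columns and symbols, and its edges are the {\em cells}. Two vertices from different classes lie in exactly one cell, and transversals are perfect matchings. For a set $H$ of cells, $V(H)$ is the set of vertices that it covers.

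A {\em word} is an integer combination of vertices, and its {\em size} $|x|$ is its $\ell_1$-norm. It is {\em balanced} if its sums over the three classes agree. We identify sets of vertices, and in particular cells, with words. Let $\|x\|_H$ be the least number of terms in an expression of $x$ as a signed sum of cells of $H$, or $\infty$ if there is none. Distances between words refer to this norm.

A {\em walk} in $H$ is a sequence of vertices in which any two consecutive ones are distinct and lie in a cell of $H$. We call $H$ {\em mixing} if there is a constant $t\ge5$ such that, for $\ell\in\{t,t+1\}$, any two vertices of $H$ are joined by at least $cn^{\ell-1}$ walks of length $\ell$. All degrees are then linear in $n$.

A {\em $\sigma$-reduction} of $H$ is a subset $H'\subseteq H$ that misses at most $\sigma n$ vertices of $H$, and in which every remaining vertex has lost at most $\sigma n$ cells. If $\sigma$ is a small enough constant, this preserves mixing. Given a set $B$ of $\beta n^2$ cells, we get an $O(\sqrt\beta)$-reduction that avoids $B$ by deleting $B$ and all vertices that lie in more than $\sqrt\beta n$ of its cells.

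We write $\Ent$ for entropy and $I(\cdot\,;\cdot)$ for mutual information, both to base $\ee$. If an event has probability $\pi$ under the joint law of $(X,Y)$ and probability $\pi_0$ under the product of the marginals, then the data processing inequality gives
\begin{equation}
\label{eq:fano}
\pi\log(1/\pi_0)\le I(X;Y)+\log 2 .
\end{equation}
Finally, every sequence in a finite abelian group $A$ splits into a subsequence with sum zero and fewer than $|A|$ other terms. We call this the {\em zero-sum fact}.

\section{Rich sets}
\label{sec:rich}

Suppose that $V(H)$ is balanced and has $3N\ge cn$ vertices. A {\em $\xi$-weighting} of $H$ is a function $p\colon H\to[c/n,C/n]$ such that $\sum_{e\ni v}p(e)=1\pm\xi$ for every $v\in V(H)$. For $W\subseteq V(H)$, let
\[
Z(W)=\sum_M\prod_{e\in M}p(e),
\]
where the sum is over the perfect matchings $M\subseteq H$ of $W$. We call $W$ {\em $\zeta$-rich} if
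\[
|V(H)\setminus W|\le\zeta n\quad\text{and}\quad\log Z(W)\ge-2N-\zeta n .
\]
Note that an $o(1)$-rich set has at least $n^{N-o(n)}$ perfect matchings. For a function $\delta$ on cells, write $\delta(M)=\sum_{e\in M}\delta(e)$.

\begin{lemma}
\label{lem:rich}
There is an absolute constant $a\in(0,1)$ with the following property. Let $p$ be a $\xi$-weighting with $n^{-1/4}\le\xi=o(1)$, and let $X$ be a balanced set of at most $\xi n$ vertices. Then $V(H)\setminus X$ contains an $O(\xi^a)$-rich set $W$. If $|\delta|\le\log n$ and $\sum p(e)|\delta(e)|=O(n)$, then we may also require that $W$ has a perfect matching $M$ with $\delta(M)=\sum_{e\cap X=\emptyset}p(e)\delta(e)+o(n)$.
\end{lemma}

\begin{proof}
Deleting $X$ changes weighted degrees by $O(\xi)$, so we may assume that $X=\emptyset$. Build a matching greedily, choosing each cell with probability proportional to $p$ among the cells that are still available.

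After $i$ steps, let $q_i=1-i/N$, and let $d_i(v)$ be the available weight at an uncovered vertex $v$. Let $\theta_i$ be the maximum of $|d_i(v)/q_i^2-1|$. A given uncovered vertex is covered in the next step with probability $(1+O(\theta_i))/(Nq_i)$, and a step changes $d_i(v)$ by $O(1/n)$. Hence $d_i(v)/q_i^2$ has increments $O(1/(nq_i^2))$ and drift $O((\theta_i+\xi)/(Nq_i))$. By Azuma's and Gr\"onwall's inequalities, with high probability $\theta_i=O(\xi q_i^{-A})$ for an absolute constant $A$, up to the step $\ell$ at which $q_\ell$ reaches $\xi^{1/(2A)}$.

The same argument applies to the sum $g_i$ of $pg$ over the available cells, where $g$ is the positive or the negative part of $\delta$. This sum has increments $O(\log n)$, and we get $g_i=q_i^3(g_0+o(n))$. So each step contributes $(g_0+o(n))/N$ to $g(M)$ in expectation, and $\delta(M)$ is as claimed with high probability.

A successful run has probability at most $\prod p(e_i)/\prod_{i<\ell}Nq_i^3(1-\theta_i)$, and each matching arises from at most $\ell!$ runs. We have $\prod Nq_i\ge\ell!$ and $\prod q_i^2\ge\ee^{-2N}$. Therefore the matchings produced by successful runs have total weight at least $\exp(-2N-O(\xi^{1/2}n))$. They cover at most $\exp(O(q_\ell\log(1/q_\ell)n))$ different sets, and one of these is the required $W$, with $a=1/(3A)$.
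\end{proof}

\begin{lemma}
\label{lem:delete}
Fix $s\ge2$. Let $p$ be a $\xi$-weighting and let $W$ be $\zeta$-rich, where $\max\{\xi,n^{-1/4}\}\le\zeta=o(1)$. Then there is a set $B$ of $O(\zeta n^2)$ cells such that every matching $P\subseteq H\setminus B$ with at most $s$ cells satisfies
\[
V(P)\subseteq W\quad\text{and}\quad Z(W\setminus V(P))\ge cZ(W).
\]
\end{lemma}

\begin{proof}
Let $|W|=3m$. We first show that any random perfect matching $M$ of $W$, with marginals $x_e=\Pr(e\in M)$, satisfies
\begin{equation}
\label{eq:entropy}
\Ent(M)\le\sum_e x_e\log(1/x_e)-2m+\pi\sum_e x_e^{3/2}.
\end{equation}
Give each row $r$ an independent uniform $\alpha_r\in[0,1]$, and reveal the cells $M_r$ in decreasing order of $\alpha_r$. By Gibbs' inequality, the conditional entropy of $M_r$ is at most $\E\log(Y_r/x_{M_r})$. Here $Y_r$ is the total $x$-weight of the cells in row $r$ that avoid all revealed cells. Each cell of row $r$ other than $M_r$ meets two further cells of $M$. Hence $\E[Y_r\mid M,\alpha_r]\le x_{M_r}+\alpha_r^2$. Now \eqref{eq:entropy} follows from Jensen's inequality and $\int_0^1\log(x+\alpha^2)\,d\alpha\le-2+\pi\sqrt x$.

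Next, choose $M$ with probability proportional to $\prod_{e\in M}p(e)$, and colour its cells independently and uniformly with $s$ colours. Let $\Pi$ be the resulting colouring of $W$. Given $\Pi$, the restrictions of $M$ to the colour classes are independent. Also
\[
\log Z(W)=\Ent(M)+\E\sum_{e\in M}\log p(e),\qquad \Ent(M\mid\Pi)\ge\Ent(M)-2m\log s .
\]

Let $x_e=\Pr(e\in M\mid\Pi)$. Put $p'(e)=s^2p(e)$ if $e$ is monochromatic and $p'(e)=0$ otherwise, and let
\[
\varphi_e=x_e\log(x_e/p'(e))-x_e+p'(e)\ge0 .
\]
A cell in $W$ that is not in $M$ is monochromatic with probability $s^{-2}$, so $\E\sum p'(e)\le(1+\xi)N+O(1)$. If $x_e>n^{-1/2}$ then $\varphi_e\ge2\pi x_e$. Applying \eqref{eq:entropy} conditionally on $\Pi$ gives
\[
\log Z(W)\le-3m+\E\sum p'(e)-\tfrac12\,\E\sum\varphi_e+\pi n^{3/4}.
\]
Since $W$ is rich, $\E\sum\varphi_e=O(\zeta n)$.

Let $\tau=s^{-3s}/(10s^2)$, and call $e$ {\em heavy} if $\Pr(e\in M)>\tau$. A heavy cell has $\E\varphi_e\ge c$, so there are $O(\zeta n)$ of them. Call $e$ {\em starved} if, with probability more than $\tau$, it is monochromatic and $x_e<p(e)$. A starved cell has $\E\varphi_e\ge c/n$, so there are $O(\zeta n^2)$ of them. Let $B$ consist of the starved cells, the cells that meet a heavy cell, and the cells not contained in $W$.

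Let $P=\{e_1,\ldots,e_j\}$ avoid $B$. With probability at least $1/2$, the vertices of $P$ lie in distinct cells of $M$. So with probability at least $s^{-3s}/2$, each $e_i$ is monochromatic in colour $i$. No $e_i$ is starved, so with probability at least $s^{-3s}/4$ we also have $x_{e_i}\ge p(e_i)$ for all $i$. By conditional independence, $\Pr(P\subseteq M)\ge c\prod p(e_i)$. The left-hand side equals $\prod p(e_i)\cdot Z(W\setminus V(P))/Z(W)$, and the lemma follows.
\end{proof}

The constant $c$ does not depend on $\zeta$. We may therefore apply Lemma~\ref{lem:delete} $O(\zeta n)$ times in succession, with a new set $B$ each time, and $W$ remains $O(\zeta)$-rich.

\section{Absorption}
\label{sec:absorb}

Let $H$ be mixing. A {\em petal} at $v$ is a set $e\setminus\{v\}$, where $v\in e\in H$. A {\em double petal} at $v$ is obtained by taking a petal $\{u,u'\}$ at $v$ and then the union of a petal at $u$ and a petal at $u'$. Modulo cells, a petal equals $-v$ and a double petal equals $v$.

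A {\em flower} at a cell $e$ is a union of petals at its three vertices, and a {\em double flower} is a union of three double petals. Each is a signed sum of the cells used to build it, which form its {\em gadget}. A petal and a double petal at the same vertex together form a flower.

In a {\em random} petal or flower, all choices are uniform, including the choice of $e$ unless $e$ is specified. Each vertex of a random gadget takes any given value with probability $O(1/n)$, and each cell with probability $O(1/n^2)$. The vertices are distinct with probability $1-O(1/n)$.

Call a set $y$ of vertices {\em $(s,\eta)$-robust} if the following holds. For every set $B$ of at most $\eta n^2$ cells, with at most $\eta n$ of them at each vertex of $y$, there are matchings $P,Q\subseteq H\setminus B$ with at most $s$ cells each such that $V(P)$ is the disjoint union of $V(Q)$ and $y$. A flower with a repeated vertex is not robust.

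A vertex is {\em good} if a random petal and a random double petal at it form a robust set with probability at least $1-10^{-4}$. A cell is {\em good} if its vertices are good, and a random flower and a random double flower at it are each robust with probability at least $0.9$. These notions depend on $(s,\eta)$. They become weaker as $s$ increases and $\eta$ decreases.

To find the matchings $P$ and $Q$ we use the following operation, which we call {\em splicing}. Let $J$ be mixing, and let $(x_1,\ldots,x_k)$ be a tuple of $k\ge2$ vertices of $J$, each with a fixed sign. Put $u=x_1$. For $i=2,\ldots,k$, choose a uniformly random walk $u=v_0,\ldots,v_\ell=x_i$ in $J$. Let $w_j$ be the third vertex of the cell through $v_{j-1}$ and $v_j$. Modulo these cells,
\[
v_0-(-1)^\ell v_\ell\equiv\sum_{j=1}^{\ell}(-1)^jw_j .
\]
We take $\ell\in\{t,t+1\}$ so that, up to an overall sign, the left-hand side is the signed sum of $u$ and $x_i$. Output $w_1,\ldots,w_{\ell-1}$ and replace $u$ by $w_\ell$, with the signs just obtained. At the end, output $u$.

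Write the output as $z=(z^\circ,z^*)$, where $z^*$ is its last coordinate, and let $m$ be its length. The vertices used that belong to neither the input nor the output are {\em inner}. Since two vertices determine a cell, the following properties hold.
\begin{enumerate}[(S1)]
\item As words, the input and the output differ by a signed sum of the cells used. Each input or output vertex occurs in one of these cells, and each inner vertex in two.
\item Given the input, $z^\circ$ determines $z$, and takes each value with probability $O(n^{-(m-1)})$.
\item The output and all input vertices other than $x_k$ determine $x_k$. The same holds for $x_{k-1}$ if $k\geq 3$.
\item The output and $x_1,\ldots,x_{k-1}$ determine the inner vertices. Each of them is an injective function of $x_1$ when the other data are fixed.
\end{enumerate}

\begin{lemma}
\label{lem:robust}
Let $J\subseteq H$ be mixing and let $1\le K\le n$. Suppose that, for each fixed $\rho$, every vertex of $J$ is within $J$-distance $\rho$ of only $O_\rho(K)$ vertices. For every $\gamma\in(0,1/2)$ there are constants $s$ and $\eta_0>0$ with the following property. Let $\eta=\eta_1K^{-\gamma}$, where $0<\eta_1\le\eta_0$ is a constant. Then the probability that a random flower has its gadget in $J$ but is not $(s,\eta)$-robust is at most $2\sqrt\eta$. The same holds for double flowers.
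\end{lemma}

\begin{proof}
Suppose not. Then with probability at least $\sqrt\eta$, the gadget lies in $J$ and has distinct vertices, and its flower $y$ is not robust. A {\em leaf} is a random gadget conditioned on this event. For each such $y$, fix a set $B_y$ of cells which shows that $y$ is not robust.

A {\em tree} of height $0$ is a leaf together with a splicing of its flower. A tree of height $j+1$ consists of two independent trees of height $j$, with outputs $z$ and $\tilde z$, together with a splicing of $(\tilde z^\circ,z^\circ,z^*,\tilde z^*)$. Denote its output by $z^+$, of length $m^+$. Let $D_1$ consist of the first subtree and $\tilde z^\circ$, and let $D_2$ consist of the second subtree and $z^\circ$.

Let $h_j=\Ent(z^*\mid z^\circ)$ at height $j$. The output of a tree is a signed sum of boundedly many cells of $J$. So two possible values of $z^*$ for the same $z^\circ$ are at bounded distance, and $0\le h_j\le\log K+O_j(1)$. By (S2) and (S3),
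\[
\Ent(z^+\mid D_i)\ge h_j+(m^+-1)\log n-O_j(1),\qquad \Ent(z^+)\le h_{j+1}+(m^+-1)\log 3n .
\]
Hence there is a $j\le100/\gamma$ for which
\begin{equation}
\label{eq:info}
I(D_i;z^+)\le h_{j+1}-h_j+O(1)\le\tfrac{\gamma}{100}\log K+O(1),\qquad i=1,2 .
\end{equation}
The implied constants do not depend on $\eta_1$.

Let $\Phi$ be a tree of height $j+1$, and let $y$ be the flower of its first leaf. Let $\Phi'$ be a second such tree with the same output, conditionally independent of $\Phi$ given that output. Then \eqref{eq:info} also bounds $I(D_i;\Phi')$. By (S1), $y$ is a signed sum of the splicing cells of $\Phi$, the gadget cells of the other leaves of $\Phi$, and all cells of $\Phi'$.

Suppose that all vertices involved are distinct, apart from the shared output. Then each vertex of $y$ occurs once in this sum, and every other vertex occurs twice, with opposite signs. So the positive cells and the negative cells form matchings $P$ and $Q$ with $V(P)=V(Q)\sqcup y$. To reach a contradiction, it suffices to show that with positive probability this happens and all these cells avoid $B_y$.

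Within each tree, the vertices are distinct with probability $1-o(1)$. Given $y$, each cell that we use from $\Phi$ is of one of two kinds. Either it passes through a prescribed vertex of $y$ and takes each value with probability $O(1/n)$, or it takes each value with probability $O(1/(\sqrt\eta n^2))$. So these cells avoid $B_y$ with probability $1-O(\sqrt\eta)$.

If $y$ were independent of $\Phi'$, then $\Phi'$ would use a cell of $B_y$ with probability $O(\sqrt\eta)$. By \eqref{eq:fano} and \eqref{eq:info}, the true probability is at most $1/10$ when $\eta_0$ is small.

Finally, consider the event that $\Phi'$ contains a vertex of the first subtree of $\Phi$, or an inner vertex of the last splicing of $\Phi$. By (S4), this event is determined by $D_1$ and $\Phi'$. If these were independent, it would have probability $O(1/(\sqrt\eta n))\le n^{-1/2}$. For the inner vertices this follows from (S4), because $\tilde z^\circ$ is independent of the first subtree and its law is at most a constant times the uniform law. By \eqref{eq:fano}, the true probability is at most $1/10$. The same argument with $D_2$ handles the second subtree, and the lemma follows.
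\end{proof}

If $J$ is a $\sigma$-reduction of $H$, then Markov's inequality shows that all but $O(\sigma+\sqrt\eta)n^2$ cells of $H$ are good.

In the next two lemmas, $H^*\subseteq H$ has a $\xi$-weighting, $|H\setminus H^*|\le\zeta n^2$, and $\max\{\xi,n^{-1/4}\}\le\zeta=o(1)$. The set $W$ is $\zeta$-rich in $H^*$, and $U\subseteq V(H^*)\setminus W$.

\begin{lemma}
\label{lem:absorb}
Fix $s$, and suppose that $\eta\le1$ and $\zeta=o(\eta^2)$. If $U$ is a signed sum of at most $\zeta n$ good cells, then there is an $O(\zeta)$-rich set $W'\subseteq W$ such that $U\cup(W\setminus W')$ has a perfect matching.
\end{lemma}

\begin{proof}
We build the matching in steps, shrinking $W$ as we go. At each step, let $B$ be the set given by Lemma~\ref{lem:delete}, together with $H\setminus H^*$. There are two kinds of step, each involving a robust set $y$.

If $y$ consists of uncovered vertices outside $W$, we can {\em absorb} it. Apply robustness to the cells of $B$ that are disjoint from $y$. Then $Q$ avoids $B$. Delete $V(Q)$ from $W$ and add $P$ to the matching.

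If every vertex of $y$ lies in at most $\eta n$ cells of $B$, we can {\em release} it. Apply robustness to $B$, delete $V(P)$ from $W$, and add $Q$ to the matching. This leaves $y$ uncovered. Only $O(\zeta n/\eta)=o(n)$ vertices lie in more than $\eta n$ cells of $B$.

Write $U=\sum\pm e_i$. We release a flower at each positive $e_i$ and a double flower at each negative $e_i$. At a vertex $v$, this produces equally many petals and double petals, apart from one extra petal if $v\in U$. The extra petal forms a cell with $v$, which we add to the matching. Match the others in advance into couples, each consisting of a petal and a double petal at the same vertex. It suffices to make every couple robust, since we can then absorb them all.

Call a petal at $v$ {\em popular} if its union with a random double petal at $v$ is robust with probability at least $0.99$. Define popular double petals in the same way. At a good vertex, a random petal or double petal is popular with probability at least $0.99$.

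When we choose the flower or double flower at $e_i$, we require that it is robust and can be released. We also require that each of its three parts forms a robust set with its partner, if the partner has already been chosen, and is popular otherwise. A random choice satisfies all this with probability at least $0.87-o(1)$. There are $O(\zeta n)$ steps in total.
\end{proof}

\begin{lemma}
\label{lem:move}
Suppose that $H_1$ contains all but $\sigma n^2$ cells of $H^*$, where $\sigma$ is a small constant. Then $W$ contains an $O(\zeta)$-rich set $W'$ such that $U\cup(W\setminus W')$ is the disjoint union of cells $e_u\ni u$ of $H^*$, for $u\in U$, and a set
\[
U'=U+\sum_{u\in U}(f_u+f'_u-e_u)\subseteq V(H_1),\qquad f_u,f_u'\in H_1\cap H^* .
\]
The cells $e_u$ are chosen one at a time, and each time at least half of the cells of $H^*$ through $u$ are permissible.
\end{lemma}

\begin{proof}
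Let $B$ be given by Lemma~\ref{lem:delete}. Only $O(\sigma+\zeta)n$ vertices lie in fewer than ten cells of $(H_1\cap H^*)\setminus B$. Choose $e_u=\{u,v,v'\}$ so that neither $v$ nor $v'$ is one of these. Choose disjoint cells $f_u\ni v$ and $f'_u\ni v'$ in $(H_1\cap H^*)\setminus B$, and delete them from $W$. Repeat for each $u\in U$.
\end{proof}

\section{Proof of Theorem~\ref{thm:structure}}
\label{sec:structure}

Throughout this section $\eps$ is a small positive constant. Call $H$ {\em $\eps$-complete} if it is an $\eps$-reduction of $L$. Such an $H$ is mixing, with absolute constants.

Let $G(H)$ be the group of balanced words on $V(H)$ modulo the cells of $H$. A {\em pair} is a difference of two symbols of $H$, and $\diam(H)$ is the largest finite norm of a pair. For a large absolute constant $\rho_1$, put
\[
D(H)=\max\{|G(H)|,\diam(H),\rho_1\},\qquad K(H)=1+n/D(H).
\]

\begin{lemma}
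\label{lem:geometry}
If $H$ is $\eps$-complete, then the following hold with absolute implied constants.
\begin{enumerate}[(a)]
\item Every balanced word $x$ on $V(H)$ is within distance $O(|x|+1)$ of a pair.
\item Let $x$ be a pair, and let $u_0,u_1,\ldots,u_k$ be vertices of one class, with $u_1,\ldots,u_k$ distinct. Then at least $ckn$ pairs are within distance $O(1)$ of one of the words $x\pm(u_j-u_0)$.
\item Every pair of finite norm is joined to $0$ by a chain of pairs whose steps have length $O(1)$.
\item We have $|G(H)|(1+\diam(H))=O(n)$, and every vertex is within distance $\rho$ of only $O_\rho(K(H))$ vertices.
\item If $V(H)$ is balanced, then $H$ has a $0$-weighting.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If $\{r,c,s\}$ and $\{r',c,s'\}$ are cells of $H$, then $r-r'\equiv s'-s$, and similarly for the other classes. Using this once or twice, we see that any difference of two vertices of one class is within distance $4$ of $(1-O(\eps))n$ pairs. These pairs have distinct first symbols and distinct second symbols. So two pairs can be rewritten as $s-s'$ and $s'-s''$, and their sum is within distance $8$ of a pair. After subtracting a multiple of a cell, $x$ is a sum of $O(|x|)$ differences.

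(b) If the $u_j$ are symbols, move most of them, including $u_0$, along one column to the class of rows. So by symmetry we may assume that they are rows. For most columns $c$, the symbol $b_0$ in row $u_0$ and column $c$ is the first symbol of a pair $b_0-b$ within distance $4$ of $x$. Let $b_j$ be the symbol in row $u_j$ and column $c$. The pairs $b_j-b$ are distinct for distinct $(j,c)$, and for most $(j,c)$ they are as required.

(c) Choose $C\ge2$ so that every balanced word of size at most $10$ is within distance $C$ of a pair. Call pairs $x,x'$ adjacent if $\|x'-x-y\|\le C$ for some pair $y$ with $\|y\|\le10C$. In particular, pairs at distance at most $9C$ are adjacent.

Define the sum of two pairs to be any pair within distance $C$ of their sum as words. Adding the same pair to two adjacent pairs gives pairs that are joined in two steps. So this addition makes the connected components into an abelian group.

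Fix a cell $e_0\in H$, and let $v_0$ denote its vertex in the class of $v$. The balanced words are freely generated by $e_0$ and the nonzero differences $v-v_0$. Send $e_0$ to zero, and send $v-v_0$ to the component of a pair within distance $C$. The resulting homomorphism kills every cell of $H$ and sends every pair to its own component. This proves (c).

(d) By (a) and (c), for each fixed $\rho'$ there are at least $c_{\rho'}|G(H)|(1+\diam(H))$ pairs at mutual distance more than $\rho'$. Suppose that $k$ vertices are within distance $\rho$ of $u_0$. By (b), each of these pairs has $ckn$ pairs within distance $\rho+O(1)$. There are at most $n^2$ pairs in all, and both statements follow.

(e) Let $b$ be a real function on $V(H)$ with the same average $\bar b$ on each class. Give the cell $\{r,c,s\}$ the weight $(b_r+b_c+b_s-2\bar b)/N$. The weighted degrees are then $b_v+O(\eps)\max|b|$. Start with $b=1$, and repeatedly apply the same correction to the error.
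\end{proof}

Suppose that $H'\subseteq H$ are both $\eps$-complete. The proof of (a) shows that every pair of $H$ is within distance $4$ of a pair of $H'$. So the natural map $G(H')\to G(H)$ is onto. If it is bijective, then $\diam(H')\ge\diam(H)-4$.

Let $\gamma=a/10$, with $a$ from Lemma~\ref{lem:rich}, and let $\sigma(H)=\eps K(H)^{-\gamma/4}$. Call $H$ {\em stable} if every $\sigma(H)$-reduction $H'$ satisfies
\[
|G(H')|=|G(H)|\quad\text{and}\quad\diam(H')\le2D(H).
\]
For a transversal $F$, call $H$ {\em $F$-closed} if $V(H)$ is a union of cells of $F$.

\begin{lemma}
\label{lem:stable}
Every $F$-closed $O(\eps)$-complete $H$ has an $O(\eps)$-reduction that is $F$-closed and stable.
\end{lemma}

\begin{proof}
As long as $H$ is not stable, pass to a reduction that shows this. Then delete the remaining vertices of the cells of $F$ that have lost a vertex. Each such step is an $O(\sigma(H))$-reduction. It either at least doubles $|G(H)|$, or preserves $G(H)$ and multiplies $D(H)$ by at least $3/2$.

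Consider the steps at which $\kappa\le K(H)<2\kappa$. By Lemma~\ref{lem:geometry}(d), $|G(H)|$ is then either of order $n/\kappa$ or $O(\kappa)$. So $O(\log2\kappa)$ groups occur, each for $O(1)$ steps. Summing $\eps\kappa^{-\gamma/4}\log2\kappa$ over the powers of two gives $O(\eps)$.
\end{proof}

From now on, let $H$ be stable, $F$-closed and $O(\eps)$-complete, and write $K=K(H)$. Apply Lemma~\ref{lem:robust} with $J=H$ and $\eta=\eta_1K^{-\gamma}$, where $\eta_1$ is small in terms of $\eps$. This gives a $\sigma(H)$-reduction $H'$ that consists of good cells. By stability, $G(H')=G(H)$. So by Lemma~\ref{lem:geometry}(a), every word $x$ on $V(H')$ that is zero in $G(H)$ satisfies
\begin{equation}
\label{eq:short}
\|x\|_{H'}\le O(|x|+1)+\diam(H').
\end{equation}

\begin{lemma}
\label{lem:small}
Suppose that $\diam(H')=o(n)$, and that the cells of $F$ inside $V(H)$ generate a subgroup of $G(H)$ of order $g=o(n)$. Then $T(L)\ge n^{(1-O(\eps))n}$.
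\end{lemma}

\begin{proof}
By the zero-sum fact, there is a union $X$ of fewer than $g$ cells of $F$ such that $V(H)\setminus X$ is zero in $G(H)$. We keep these cells and the cells of $F$ outside $V(H)$.

Lemma~\ref{lem:rich} gives a $\zeta$-rich set $W\subseteq V(H)\setminus X$. By Lemma~\ref{lem:move}, we may replace the uncovered vertices by a set $U\subseteq V(H')$ of size $O(\zeta n)$. This set is zero in $G(H)$.

If $K$ is bounded, then $\eta$ is bounded below, and both $\zeta$ and $\|U\|_{H'}/n$ are $o(1)$ by \eqref{eq:short}. If $K\to\infty$, then $g$ and $\diam(H')$ are $O(n/K)$, and we may take $\xi=O(K^{-1/4})$. Now $\zeta$ and $\|U\|_{H'}/n$ are $O(K^{-a/4})=o(\eta^2)$.

In both cases Lemma~\ref{lem:absorb} applies. It leaves an $o(1)$-rich set, every perfect matching of which extends to a transversal.
\end{proof}

It remains to understand a linear diameter. For a labelling $\lambda\colon V(L)\to\Z_n$, extended linearly to words, let $\delta(e)$ be an integer of least absolute value that is congruent to $\lambda(e)$. We call $L$ {\em nearly cyclic} if there is a labelling with the following two properties.
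\begin{enumerate}[(N1)]
\item The limit of the average of $\min\{|\delta(e)|,C\}$ over all cells stays bounded as $C\to\infty$.
\item For each $\sigma>0$, the map $\lambda$ is $O_\sigma(1)$-to-one outside a set of $\sigma n$ vertices.
\end{enumerate}

\begin{lemma}
\label{lem:circle}
If $\diam(H')\ge cn$, then either $L$ is nearly cyclic or $T(L)\ge n^{(1-O(\eps))n}$.
\end{lemma}

\begin{proof}
Here $K$ and $|G(H)|$ are bounded, and $\eta$ is bounded below. All norms in this proof refer to $H'$. Let $\TT=\mathbb R/\Z$, and write $|\cdot|_\TT$ for the distance to $0$.

\smallskip
{\em A compact group.}
Let $\Gamma$ be the group of sequences of balanced words of size $o(n)$ on $V(H')$, modulo those of norm $o(n)$. Give it the metric $\lim\min\{1,\|x-y\|/n\}$. By Lemma~\ref{lem:geometry}(a), $\Gamma$ is the ultralimit of the sets of pairs, so it is complete.

By (b), a set of pairs whose mutual distances exceed a large constant has $O(n)$ elements. By (c), every ball of radius $\theta n$ around a pair contains $c\theta n$ such pairs. So $\Gamma$ is totally bounded, and hence compact. By (c) again, its identity component $\Gamma_0$ consists of the sequences of finite norm. In particular $\Gamma_0\ne0$.

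\smallskip
{\em From characters to labellings.}
Let $\chi\colon\Gamma\to\TT$ be a continuous character that is nontrivial on $\Gamma_0$. We construct a map $f=f_\chi\colon V(H')\to\TT$, extended linearly, such that
\begin{equation}
\label{eq:f}
|f(e)|_\TT=O(1/n)\ \text{ for } e\in H',\qquad |\lim f(x)-\chi(x)|_\TT\le1/10\ \text{ for } x\in\Gamma .
\end{equation}

Let $\tau=10^{-3}$. By evaluating $\chi$ at the nearest point of a fine finite net, we get $\theta>0$ and functions $\chi_n$ on the balanced words of size at most $\theta n$. They are additive up to $\tau$, are within $\tau$ of $0$ on words of norm at most $\theta n$, and approximate $\chi$ within $\tau$.

Let $\ell=\lfloor\theta n/20\rfloor$ and $|x|\le10$. Lift the values $\chi_n(jx)$, $j\le\ell$, to reals $a_j$ with $|a_{j+1}-a_j-a_1|\le\tau$. By induction on $j$, we have $|a_{i+j}-a_i-a_j|\le\tau$ whenever $i+j\le\ell$. Put $f_0(x)=a_\ell/\ell$. Consider the largest of the errors $|a_j-jf_0(x)|$. Replacing $j$ by $\ell-j$ if necessary and then doubling it shows that this error is at most $3\tau$.

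It follows that the first $\ell$ multiples of $f_0(x+y)-f_0(x)-f_0(y)$ are all within $10\tau$ of an integer. So this quantity is $O(1/n)$ modulo $1$. The same holds for $f_0(e)$ when $e\in H'$. Set $f(v)=f_0(v-v_0)$, with $v_0$ as in the proof of Lemma~\ref{lem:geometry}(c). Then \eqref{eq:f} holds for cells and pairs, and Lemma~\ref{lem:geometry}(a) extends it to all of $\Gamma$.

Since $\chi(\Gamma_0)=\TT$, some pair $x$ of finite norm has $|f(x)|_\TT\ge1/3$. Along a chain from $0$ to $x$, the values of $f$ move in steps of size $O(1/n)$. So the counting in the proof of Lemma~\ref{lem:geometry}(d) shows that each arc of length $1/n$ contains $f(v)$ for only $O(1)$ vertices $v$.

\smallskip
{\em The first alternative.}
An {\em arm} at a vertex $v$ of $L$ is a uniformly random cell through $v$ whose other two vertices lie in $V(H')$. Choose a uniformly random cell $e$ of $L$ and independent arms at its vertices. Let $y$ be the word formed by the six new vertices. Suppose that, for some $\chi$ as above,
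\begin{equation}
\label{eq:finite}
\sup_C\,\lim\,\E\min\{n|f_\chi(y)|_\TT,C\}<\infty .
\end{equation}
Choose one arm $\{v,u,u'\}$ at each vertex $v$, independently, and put $\lambda(v)=\lfloor-nf(u+u')\rfloor\in\Z_n$. Then $|\delta(e)|=n|f(y)|_\TT+O(1)$. Each arm affects only $n$ cells, so (N1) holds with high probability by Chebyshev's inequality.

Also $\lambda(v)=nf(v)+O(1)$ whenever the arm at $v$ belongs to $H'$. So $\lambda$ is $O(1)$-to-one on a set $V_0$ that contains $0.9n$ vertices of each class. Now suppose that $k$ rows have the same label, and that each has $0.9n$ cells with $|\delta|\le C$. Some column contains $0.7k$ of these cells with symbols in $V_0$. These symbols have $O(C)$ labels, so $k=O(C)$. The same holds for the other classes, and (N2) follows from (N1).

\smallskip
{\em The second alternative.}
Suppose that \eqref{eq:finite} fails for every $\chi$ that is nontrivial on $\Gamma_0$. We extend the random configuration above to a {\em block}. {\em Open} each cell of $F$ that contains a vertex of $e\setminus V(H)$, and choose a further arm at every vertex of an opened cell that is not in $e$. Let $A$ consist of $e$ and the further arms, and let $A'$ consist of all the arms. Barring coincidences, these are matchings with $V(A')=V(A)\sqcup y$, and $V(A)\setminus V(H)$ is the union of the opened cells.

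Take a finite number of families of $\beta n$ independent blocks each, and assign a character $\chi$ to each family. Discard the blocks that have a coincidence or meet another block. Given a block, it meets another one with probability $O(\beta)$. For fixed $C$, the sum of $\min\{|f_\chi(y)|_\TT,C/n\}$ over a family is concentrated about its mean, and this mean tends to infinity with $C$. The discarded blocks account for an $O(\beta)$ fraction of it in expectation.

The dual of $\Gamma$ is countable. Let $\beta\to0$ and let the number of families grow, both slowly. We obtain $o(n)$ disjoint blocks, divided into families, such that each $\chi$ is assigned to infinitely many families and $\sum|f_\chi(y)|_\TT\to\infty$ in each of them.

As in Lemma~\ref{lem:small}, choose a union $X$ of $O(1)$ cells of $F$ such that $V(H)\setminus X$ is zero in $G(H)$. Discard the blocks that meet $X$. By the zero-sum fact, we can discard $O(1)$ further blocks so that the words $V(A)\cap V(H)$ of the remaining ones sum to zero in $G(H)$.

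Start with the cells of $X$, the matchings $A$, and the unopened cells of $F$ outside $V(H)$. Take an $o(1)$-rich set $W$ that avoids $X$ and the blocks, and apply Lemma~\ref{lem:move} to the uncovered vertices outside the blocks. The resulting uncovered set $U\subseteq V(H')$ has size $o(n)$, contains every $y$, and is zero in $G(H)$. So it defines an element of $\Gamma_0$.

Each family contains a {\em bundle} of blocks with $|f_\chi(\sum y)|_\TT\ge1/4$. Indeed, either one block suffices or we can add up small values of the same sign. Let $b_\chi\in\Gamma$ be a limit point of the sums of the bundles for $\chi$. By \eqref{eq:f}, $\chi(b_\chi)\ne0$. So every character that kills all the $b_\chi$ kills $\Gamma_0$, and the closed subgroup generated by the $b_\chi$ contains $\Gamma_0$. Since $\Gamma$ is compact, nonnegative combinations of the $b_\chi$ are dense in this subgroup. Each such combination is a limit of sums of distinct bundles.

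Hence some set of blocks satisfies $\|U-\sum y\|=o(n)$. Replace $A$ by $A'$ in these blocks, and finish with Lemma~\ref{lem:absorb}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Take a sequence of counterexamples with $C\to\infty$. Let $F$ be a transversal, and apply Lemma~\ref{lem:stable} to $L$, with a small multiple of the given $\eps$. By Lemmas~\ref{lem:small} and~\ref{lem:circle}, either $L$ is nearly cyclic or $|G(H)|\ge cn$.

In the first case, take $G=\Z_n$ and let $S$ be a bounded interval around $0$. In the second case, take $G=G(H)$, $S=\{0\}$ and $\lambda(v)=v-v_0$ on $V(H)$. By Lemma~\ref{lem:geometry}(d), the diameter is bounded and every label is used $O(1)$ times on $V(H)$. Either way we have a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}
\label{sec:main}

Let $F_1,\ldots,F_m$ be disjoint transversals with $m\ge\alpha n$, and let $\eps$ be small in terms of $\alpha$. Take a stable $F_1$-closed $H$ as in Section~\ref{sec:structure}. By Lemmas~\ref{lem:small} and~\ref{lem:circle}, we are done unless $|G(H)|\ge cn$ or $L$ is nearly cyclic.

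Suppose that $|G(H)|\ge cn$. Some $F_i$ has only $O(\eps n/\alpha)$ cells outside $H$. Restrict $H$ to $V(F_i\cap H)$, and pass to a stable $F_i$-closed reduction $\tilde H$. By Lemma~\ref{lem:geometry}(d), the diameter of $\tilde H$ and of its reductions is bounded, and so is the kernel of $G(\tilde H)\to G(H)$. This kernel contains all cells of $F_i$ inside $V(\tilde H)$. So Lemma~\ref{lem:small} applies.

We may therefore assume that $L$ is nearly cyclic. Let $C_n\le\log n$ tend to infinity slowly. Call the cells with $|\delta(e)|>C_n$ {\em discarded}, and reset $\delta$ to $0$ on them. By (N1), there are $o(n^2)$ discarded cells, $\sum|\delta(e)|=O(n^2)$, and
\begin{equation}
\label{eq:ui}
\text{the sum of $|\delta|$ over any $o(n^2)$ cells is $o(n^2)$.}
\end{equation}
The next proposition says that the sum of $\delta$ is the only remaining obstruction.

\begin{prop}
\label{prop:cyclic}
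Let $H$ be mixing, and let $p\colon H\to[c/n,C/n]$ have all weighted degrees $1+o(1)$. Then $H$ has an $o(1)$-reduction $H^\dagger$ with the following property. If a matching $F\subseteq H^\dagger$ covers all but $o(n)$ vertices of $H$, and
\[
\delta(F)=\sum_e p(e)\delta(e)+o(n),
\]
then $V(F)$ has at least $n^{|F|-o(n)}$ perfect matchings.
\end{prop}

\begin{proof}
For each $\sigma>0$, there is a $\sigma$-reduction $J$ of $H$ with no discarded cells, on which $\delta$ is bounded and $\lambda$ is $O(1)$-to-one. Vertices at bounded $J$-distance have labels that differ by a bounded integer. So Lemma~\ref{lem:robust} applies with $K=1$. Hence the limiting proportion of cells of $H$ that are not good tends to $0$ as $s\to\infty$ and $\eta\to0$.

Fix such a reduction $H_1$, for a small constant $\sigma$, all of whose cells are good for some fixed $(s,\eta)$. Adjoin a formal generator $\iota$ with $\lambda(\iota)=1$. For a cell $e$ that is not discarded, put $\hat e=e-\delta(e)\iota$, so that $\lambda(\hat e)=0$. Let $\Omega$ be the group of words on $V(H_1)\cup\{\iota\}$ with label $0$. In the next claim, norms count terms $\pm\hat e$ with $e\in H_1$.

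\begin{claim}
\label{cla:lattice}
There are $r$ and a lattice $R\subseteq\Z^r$, both independent of $n$, and words $k_1,\ldots,k_r\in\Omega$ of bounded size, with the following properties.
\begin{enumerate}[(i)]
\item Every $x\in\Omega$ is within distance $O(|x|)$ of a word $\sum a_jk_j$ with $|a|=O(|x|)$.
\item The word $\sum a_jk_j$ has finite norm if and only if $a\in R$, and its norm is then $O(|a|)$.
\end{enumerate}
\end{claim}

\begin{proof}
First consider the words of $\Omega$ whose size is at most a given constant. Pad each with $v-v$ if necessary, and splice its vertices in $H_1$. There are boundedly many sign patterns. For a pattern with output length $\ell$, (S2) shows that each word is at bounded distance from $cn^{\ell-1}$ words $z+j\iota$ with $j=O(1)$. These have label $0$, and $\lambda$ is $O(1)$-to-one, so there are only $O(n^{\ell-1})$ such words in all. Hence the words under consideration lie within bounded distance of boundedly many representatives.

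The labels of $V(H_1)\cup\{\iota\}$ form a generating set of positive density in $\Z_n$. So each $g\in\Z_n$ is the label of a word $w(g)$ of bounded size, where $w(0)=0$. Let $k_1,\ldots,k_r$ be representatives for the words
\[
v-w(\lambda(v))\qquad\text{and}\qquad w(g)+w(g')-w(g+g').
\]
Let $b(v)$ and $b(g,g')$ be the basis vectors of $\Z^r$ that correspond to their representatives. Adding up the terms of $x$ one at a time gives (i).

For a large constant $\rho$, let $R$ be generated by the vectors $a$ with $|a|\le\rho$ and $\|\sum a_jk_j\|\le\rho$. There are finitely many possibilities for $r$ and for this set of vectors, so they are constant along the ultrafilter. Modulo $R$, the function $b(g,g')$ is symmetric, vanishes when $g=0$, and satisfies the cocycle identity. So
\[
(a,g)+(a',g')=(a+a'+b(g,g'),g+g')
\]
defines an abelian group on $(\Z^r/R)\times\Z_n$. Extend $v\mapsto(b(v),\lambda(v))$ to a homomorphism $\psi$ on words.

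For $x\in\Omega$ we have $\psi(x)=(a,0)$, where $a$ is the vector produced in (i). If $\rho$ is large enough, it follows that $\psi(\hat e)=0$ for $e\in H_1$, and that $\psi(k_j)$ is the $j$-th basis vector. So if $\sum a_jk_j$ has finite norm, then $a\in R$. Conversely, $R$ is a fixed lattice, so every $a\in R$ is a sum of $O(|a|)$ of its generators.
\end{proof}

The claim gives a homomorphism $\kappa\colon\Omega\to\Z^r/R$. We now extend it to the cells outside $H_1$. For each $v\in V(H)\setminus V(H_1)$, choose independently a random cell $e(v)\in H$ through $v$ whose other vertices lie in $V(H_1)$. Define a homomorphism $\phi$ on words by $\phi(v)=v-\widehat{e(v)}$ for these $v$, while $\phi$ fixes $V(H_1)$ and $\iota$.

Let $e$ be a random cell of $H$. With probability $1-o(1)$ no discarded cell is involved in $\phi(\hat e)$, and then $\phi(\hat e)\in\Omega$. By (N1), its size has a tight distribution, and hence so does $\kappa(\phi(\hat e))$. Let $A\le\Z^r/R$ be generated by the values that have positive limiting probability. Then $\kappa(\phi(\hat e))\in A$ with probability $1-o(1)$.

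Finitely many of these values generate $A$. After weakening $(s,\eta)$, each of them is attained by an outcome whose at most four cells are good and have bounded $\delta$. The preimage of $A$ in $\Z^r$ is a fixed lattice, so Claim~\ref{cla:lattice} gives the following.
\begin{equation}
\label{eq:linear}
\text{If $x\in\Omega$ and $\kappa(x)\in A$, then $x$ is a signed sum of $O(|x|)$ terms $\hat e$ with $e$ good.}
\end{equation}

Fix the cells $e(v)$ so that $\kappa(\phi(\hat e))\in A$ for all but $o(n^2)$ cells $e\in H$. Let $H^\dagger$ be an $o(1)$-reduction that avoids the exceptions. If $x\in\Omega$ is any signed sum of terms $\hat e$ with $e\in H^\dagger$, then $x=\phi(x)$, and so $\kappa(x)\in A$.

Now let $F$ be as in the statement, and let $H^*$ consist of the cells of $H^\dagger$ inside $V(F)$. Then $p$ is an $o(1)$-weighting of $H^*$. By Lemma~\ref{lem:rich} and \eqref{eq:ui}, there is an $o(1)$-rich set $W$ that has a perfect matching $M$ with $\delta(M)=\delta(F)+o(n)$.

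Apply Lemma~\ref{lem:move} to $U=V(F)\setminus W$. Choose each $e_u$ so that $|\delta(e_u)|$ is at most twice the average of $|\delta|$ over the cells at $u$. By \eqref{eq:ui}, $\sum|\delta(e_u)|=o(n)$. Therefore
\[
\sum_{e\in F}\hat e-\sum_{e\in M}\hat e+\sum_{u\in U}(\hat f_u+\hat f'_u-\hat e_u)=U'+j\iota
\]
with $j=o(n)$. This word lies in $\Omega$, has size $o(n)$, and is mapped into $A$ by $\kappa$. Apply \eqref{eq:linear} and forget $\iota$. We find that $U'$ is a signed sum of $o(n)$ good cells, and Lemma~\ref{lem:absorb} completes the proof.
\end{proof}

It remains to choose a weighting that agrees with one of the given transversals. Call $q\colon L\to[0,C/n]$ a {\em near-weighting} if the deviations of its weighted degrees from $1$ sum to $o(n)$ in absolute value. Its {\em value} is $\lim\sum q(e)\delta(e)/n$. The average of any $cn$ of the transversals $F_i$ is a near-weighting, and so is the constant function $1/n$.

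The numbers $\delta(F_i)/n$ have a limiting distribution $\nu$ on $\mathbb R$. Call $F_i$ {\em typical} for a given set of $o(n^2)$ cells if it contains $o(n)$ of them and their total $|\delta|$ is $o(n)$. By \eqref{eq:ui}, all but $o(n)$ of the $F_i$ are typical. There are two cases.

\smallskip
{\em Case 1: some point $\mu$ in the support of $\nu$ lies strictly between the values of two near-weightings.}
A convex combination of these two and the constant function gives a near-weighting $p\ge c/n$ with value $\mu$. Let $H$ be an $o(1)$-reduction of $L$ on which all weighted degrees are $1+o(1)$.

For each $\theta>0$, linearly many $i$ satisfy $|\delta(F_i)/n-\mu|<\theta$. So we can choose an $F_i$ that is typical for $L\setminus H^\dagger$ and has $\delta(F_i)=\mu n+o(n)$. Apply Proposition~\ref{prop:cyclic} to $F_i\cap H^\dagger$, and keep the other $o(n)$ cells of $F_i$. This gives $n^{n-o(n)}$ transversals.

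\smallskip
{\em Case 2: there is no such point.}
Every point in the support of $\nu$ is a limit of values of near-weightings. So $\nu$ is supported on the infimum and the supremum of these values. Negating $\lambda$ if necessary, we may assume that $\nu$ has an atom at the infimum $\mu$. Take a set $\mathcal I$ of $d\ge cn$ indices with $\delta(F_i)=\mu n+o(n)$. Let $H=\bigcup_{i\in \mathcal I}F_i$, and let $p=1/d$ on $H$.

Partition the vertices into as many parts of linear size as possible, subject to only $o(n^2)$ cells of $H$ meeting more than one part. Each part has at least $d$ vertices, so the number of parts is bounded. Pass to an $o(1)$-reduction with no crossing cells, and let $H_1,\ldots,H_k$ be its parts.

Each $H_j$ is mixing. To see this, consider the graph that joins two vertices when they lie in a cell of $H_j$. All its degrees are $(2+o(1))d$. Sets of at most $d$ vertices have edge expansion bounded below because of the degrees. Larger sets, up to half of the part, do so by the maximality of the partition. By Cheeger's inequality, the second eigenvalue of the random walk is at most $1-c$. The graph is an edge-disjoint union of triangles, so its least eigenvalue is at least $-1/2$. One step of the walk already has bounded density. So after a bounded number of steps, all transition probabilities are within a factor $2$ of the stationary ones.

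For each $j$, the numbers $\delta(F_i\cap H_j)/n$, $i\in \mathcal I$, converge in distribution to a constant. Otherwise we could replace $p$ on $H_j$ by the average of the matchings $F_i\cap H_j$ over a linear number of indices with smaller values. This would give a near-weighting with value less than $\mu$.

Hence we can choose $i\in \mathcal I$ such that $F_i$ is typical for $H\setminus\bigcup_j H_j^\dagger$ and
\[
\delta(F_i\cap H_j^\dagger)=\sum_{e\in H_j}p(e)\delta(e)+o(n)\qquad\text{for every } j .
\]
Apply Proposition~\ref{prop:cyclic} in each part, and keep the other $o(n)$ cells of $F_i$. Again we obtain $n^{n-o(n)}$ transversals. This completes the proof of Theorem~\ref{thm:main}. \qed

\section{Concluding remarks and open questions}
\label{sec:concl}

Our proof fixes a small proportion of the cells and counts the ways to choose the others. Each fixed cell costs a factor of about $n$. This is why we do not reach the precision of Conjecture~\ref{conj:ddk}.

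Some exponential loss compared with the maximum is unavoidable, even for squares with a mate. For odd $q$, Luria's square~\cite{Lu26} is defined on $\Z_3\times\Z_q$ by
\[
L((i,a),(j,b))=(i+j,\ a+b+\mathbf 1_{i=j=0}).
\]
It has at most $((2/3+o(1))n/\ee^2)^n$ transversals, and it is orthogonal to the square with entries $(i-j,a-b)$.

\begin{question}
Is there a constant $c>0$ such that every large Latin square with an orthogonal mate has at least $(cn/\ee^2)^n$ transversals? If so, what is the best constant?
\end{question}

For squares with only a few disjoint transversals, Theorem~\ref{thm:structure} confines the problem to the nearly abelian case. There the examples of~\cite{GW24} show that the exponent can drop when $n$ is even, but it is not clear how far.

\begin{question}
Is there a constant $c>0$ such that every large Latin square has either no transversal or at least $n^{cn}$ of them? For odd $n$, can $c$ be taken arbitrarily close to $1$?
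\end{question}

A positive answer to the second part would show that Ryser's conjecture implies Conjecture~\ref{conj:ddk} up to a factor $n^{o(n)}$.

\end{document}
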